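\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Rq}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Neg}{neg}

\begin{document}

\title[A tagged particle in the Calogero--Moser gas]{Brownian motion and large deviations of a tagged particle in the Calogero--Moser gas}
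\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Newtonian gas
\[
\ddot x_j=\sum_{k\neq j}\frac{2g^2}{(x_j-x_k)^3},\qquad j\in\Z,
\]
in thermal equilibrium. At every density, temperature and coupling, we prove that the rescaled trajectory of a tagged particle converges to a Brownian motion, whose variance we express through the Lambert function. The displacements of all the particles converge jointly to a Gaussian field of L\'evy--Chentsov type. We also compute the large deviations of the current and of the tagged particle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Calogero--Moser gas} consists of particles $\cdots<x_j<x_{j+1}<\cdots$ of unit mass on the line, which repel each other through the pair potential $g^2/x^2$, $g>0$:
\begin{equation}\label{CM}\tag{CM}
\dot x_j=p_j,\qquad \dot p_j=\sum_{k\neq j}\frac{2g^2}{(x_j-x_k)^3}.
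\end{equation}
The dynamics is deterministic. The only randomness is in the initial state, which is drawn from thermal equilibrium at inverse temperature $\beta>0$.

A classical problem of statistical mechanics is to deduce from Newton's equations, at fixed positive density, that one particle of a fluid performs a Brownian motion on long time scales. In one dimension this is understood for hard points and hard rods \cite{Ha65,LP67,Sp69}, which reduce to free motion, and for the harmonic chain \cite{MM60}, which is linear. Recently, Aggarwal and Nicoletti \cite{AN26} proved it for the Toda lattice, assuming that a density parameter is small. In all these models only nearest neighbours interact. We know of no such result for a fluid in which all pairs interact through a nonlinear force.

Here we solve the problem for \eqref{CM}, with no restriction on the parameters. Dilating space and time by the same factor only changes $g$, so we take the density equal to one. We define equilibrium through periodic configurations, $x_{j+N}=x_j+N$ and $p_{j+N}=p_j$ with $N\geq3$. For these, \eqref{CM} is the Hamiltonian flow of
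\begin{equation}\label{H}
H=\frac12\sum_{j=1}^Np_j^2+\sum_{1\le j<k\le N}b(x_k-x_j)^2,\qquad b(x)=\frac{g\kappa}{2\sin(\kappa x/2)},\quad \kappa=\frac{2\pi}{N},
\end{equation}
because $b(x)^2=\sum_{m\in\Z}g^2(x+mN)^{-2}$. Conservation of energy excludes collisions. Let $r_j=x_j-x_{j-1}$. Under the Gibbs measure $\PP_N$, we set $x_0(0)=0$ and give $(r(0),p(0))$ the density proportional to $e^{-\beta H}$ on $\{r_j>0,\ r_1+\dots+r_N=N\}\times\R^N$. The law of $(r,p)$ is invariant under the flow and under shifts of the labels.

To state the results, put $a=2\pi g$. For $\zeta>0$, let $W(\zeta)>0$ solve $We^{aW}=\zeta$, so that $W$ is a rescaled Lambert function. Define
\begin{equation}\label{rho}
w(\la)=W\big(ze^{-\beta\la^2/2}\big),\qquad \rho=\frac{w}{1+aw},\qquad \chi=\rho\,(1-a\rho)^2 .
\end{equation}
The integral $\int_\R\rho$ increases continuously from $0$ to $\infty$ with $z$, and we fix $z>0$ by $\int_\R\rho=1$. Differentiation gives
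\begin{equation}\label{rho'}
\rho'(\la)=-\beta\la\chi(\la).
\end{equation}

\begin{theorem}\label{thm:BM}
Let $g,\beta>0$, and let $T,N\to\infty$ with $T/N\to0$. Under $\PP_N$, the process $\big(T^{-1/2}x_0(Tt)\big)_{t\ge0}$ converges in law in $C([0,\infty))$ to $\sigma B$, where $B$ is a standard Brownian motion and
\[
\sigma^2=\frac{2\rho(0)}{\beta}=\frac2\beta\,\frac{W(z)}{1+2\pi gW(z)} .
\]
For each $t$, all the moments converge as well.
\end{theorem}

\begin{Rq}
As $g\to0$, $\sigma^2$ tends to $\sqrt{2/(\pi\beta)}=\E|p_0|$, the value for hard points. As $\beta\to\infty$, $\sigma^2\sim(\pi g\beta)^{-1}$, the value for a harmonic crystal with sound speed $\pi g$.
\end{Rq}

\begin{Rq}
The condition $T/N\to0$ is necessary. The motion of the centre of mass contributes to $T^{-1/2}x_0(Tt)$ an independent Gaussian term of variance $t^2T/(\beta N)$.
\end{Rq}

The next theorem describes all the particles at once. For $Tu\in\Z$ set
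\[
D_T(u,t)=T^{-1/2}\big(x_{Tu}(Tt)-x_{Tu}(0)\big),
\]
and interpolate linearly in $u$. Given a standard white noise $\xi$ on $\R^2$, let
\begin{equation}\label{LC}
D(u,t)=\iint\big(\one_{y<u}-\one_{y+\la t<u}\big)\sqrt{\chi(\la)}\;\xi(dy,d\la).
\end{equation}
This is the net flux through $u$ of a noise carried by the straight lines $y+\la t$. In other words, it is the time increment of a L\'evy--Chentsov field.

\begin{theorem}\label{thm:field}
Under the assumptions of Theorem~\ref{thm:BM}, $D_T$ converges in law to $D$ in $C(\R\times[0,\infty))$, for the topology of locally uniform convergence.
\end{theorem}

Since $N$ may grow arbitrarily fast, both theorems apply to the infinite gas.

\begin{corollary}[The infinite gas]\label{cor:inf}
The laws of $(x_j(\cdot))_{j\in\Z}$ under $\PP_N$ are tight in $C^1(\R)^\Z$. Under any limit point $\PP$, the paths never collide and solve \eqref{CM} in integrated form, and the gaps and momenta are stationary. The conclusions of Theorems~\ref{thm:BM} and~\ref{thm:field} hold under $\PP$ as $T\to\infty$.
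\end{corollary}

Our last result concerns displacements of order $t$. For it we use the grand canonical ensemble rather than the periodic one. Let $\QQ_R$ be the probability measure proportional to $\sum_{n\ge0}\frac{z^n}{n!}e^{-\beta H}dx\,dp$ on finite configurations in $[-R,R]$, where now $b(x)=g/x$ in $H$. The particles then move on the whole line. The current through the ray of speed $v$ is
\[
J_v(t)=\#\{j:\ x_j(0)<0\}-\#\{j:\ x_j(t)<vt\}.
\]
Let $x_*$ be the leftmost particle that starts in $[0,\infty)$, with $x_*\equiv+\infty$ if there is none.

\begin{theorem}\label{thm:LD}
Let $t\to\infty$ and $R/t\to\infty$. For all $v,\theta\in\R$, the quantity $t^{-1}\log\E_{\QQ_R}e^{\theta J_v(t)}$ converges to
\begin{equation}\label{Lambda}
\Lambda_v(\theta)=\int_\R|\la-v|\Big[W\big(ze^{-\beta\la^2/2+\theta\sgn(\la-v)}\big)-W\big(ze^{-\beta\la^2/2}\big)\Big]d\la .
\end{equation}
Consequently $J_v(t)/t$ satisfies a large deviation principle with speed $t$, whose rate function is the Legendre transform $\Lambda_v^*$. For $v>0$,
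\[
\frac1t\log\QQ_R\big(x_*(t)\ge vt\big)\longrightarrow\min_{\theta\in\R}\Lambda_v(\theta),
\]
and for $v<0$ the same formula holds for the event $x_*(t)<vt$.
\end{theorem}

\begin{Rq}
For $v=0$ the integral is elementary. With $F=W+aW^2/2$,
\[
\Lambda_0(\theta)=\beta^{-1}\big[F(ze^\theta)+F(ze^{-\theta})-2F(z)\big].
\]
In particular $\Lambda_0''(0)=\sigma^2$, in agreement with Theorem~\ref{thm:BM}.
\end{Rq}

The Gaussian limits rest on one property of the flow: the response matrix $t^{-1}\partial x_k(t)/\partial p_j(0)$ is \emph{doubly stochastic}. The explicit formula for the solution shows that, on large scales, this matrix is the kernel of free transport with velocities given by the spectrum of the Lax matrix. An integration by parts in the momenta then turns a law of large numbers for the response matrix into a central limit theorem for the displacements. We need no mixing estimate and no localization of Lax eigenvectors, the latter being the starting point of \cite{AN26}.

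\medskip
\noindent\textbf{Related works.} \textit{Tagged particles and currents.} For hard spheres, Brownian motion is derived in \cite{BGS16} in a low density limit. Simulations of one-dimensional Hamiltonian systems are reported in \cite{RDNS15}. The L\'evy--Chentsov field appears for hard rods in \cite{FFGS23} and, in a dressed form, for the Toda lattice in \cite{AN26}. Formula \eqref{Lambda} has the form predicted by the ballistic fluctuation theory of Doyon and Myers \cite{DM20}. For $g=0$ it reduces to the hard point result of \cite{HSD14}.

\textit{The Calogero--Moser gas.} Its thermodynamics goes back to Choquard \cite{Cho00}. The formula \eqref{rho} for the density of states and the free streaming of quasiparticles are discussed in \cite{BKMC21} and \cite[Chapter 11]{Spo23}. An exact microscopic transport equation is derived in \cite{BE26}. To our knowledge, no limit theorem for the trajectories was available.

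\textit{Techniques.} Taking a scaling limit inside an explicit solution formula is the method of G\'erard \cite{Ge23} and Badreddine \cite{Ba24} for the zero-dispersion limits of the Benjamin--Ono and Calogero--Moser derivative NLS equations. Proposition~\ref{prop:K} does this for the particle system. Lemma~\ref{lem:IBP} is a fluctuation--dissipation identity \cite{Ku66}, which we use as a Stein identity in the manner of \cite{Cha09}. Convexity in the gap variables is a standard tool for Riesz gases, see \cite{Bou21}.

\section{The explicit formula and the response matrix}

In this section we compute how the positions respond to a change of the initial momenta. We first recall what we need from the integrability of \eqref{CM}.

Consider $n$ particles, either on the line, with $b(x)=g/x$, or on a circle of length $\ell$, with $b$ as in \eqref{H} and $\kappa=2\pi/\ell$. Set
\[
X=\diag(x_j),\qquad L_{jj}=p_j,\qquad L_{jk}=i\,b(x_j-x_k)\quad(j\ne k).
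\]
The Lax matrix $L$ is Hermitian and $\Tr L^2=2H$. On the circle we write $U^s=e^{is\kappa X}$. Replacing $x_j$ by $x_j+\ell$ conjugates $L$ by a diagonal matrix of signs, so it changes neither the spectrum nor the diagonal entries $f(L)_{jj}$. Unless a time is indicated, all quantities are taken at time zero.

\begin{theorem}[\cite{KKS78,OP81,Ru95}]\label{thm:known}\leavevmode
\begin{enumerate}
\item[(i)] On the line, the $x_j(t)$ are the eigenvalues of $X+tL$.
\item[(ii)] On the circle, the $e^{i\kappa x_j(t)}$ are the eigenvalues of $U^{1/2}e^{i\kappa tL}U^{1/2}$.
\item[(iii)] On the circle, the ordered eigenvalues of $L$ map the measure $dx\,dp/n!$ on $(\R/\ell\Z)^n\times\R^n$ to the measure $\ell^n d\la$ on
\[
\{\la\in\R^n:\ \la_{\alpha+1}-\la_\alpha>a/\ell\ \text{ for }1\le\alpha<n\}.
\]
\end{enumerate}
\end{theorem}

Part (iii) says that Ruijsenaars' action-angle map preserves volume. Parts (ii) and (iii) can also be read in \cite[Sections 1--3]{FA10}, where the angles are $\kappa x_j$ and the coupling is $g\kappa$.

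Until Section~\ref{sec:LD} we take $n=\ell=N$. Matrices are indexed by any $N$ consecutive labels, identified with $\Z/N\Z$.

\begin{prop}\label{prop:K}
For every initial datum and every $t\in\R$, there is a doubly stochastic matrix $K_t$ such that
\[
\frac{\partial x_k(t)}{\partial p_j(0)}=t\,K_t(k,j).
\]
Moreover, for every $q\in\kappa\Z$,
\begin{equation}\label{transport}
\frac1N\sum_j\Big|\sum_kK_t(k,j)\,e^{iq(x_k(t)-x_j(0))}-\big(e^{iqtL}\big)_{jj}\Big|\le 2g|t|q^2 .
\end{equation}
\end{prop}

\begin{proof}
The unitary matrix $V=U^{1/2}e^{i\kappa tL}U^{1/2}$ has simple eigenvalues $e^{i\kappa x_k(t)}$, because the particles never meet. Let $(f_k)$ be corresponding orthonormal eigenvectors. The matrix $E_j=\partial_{p_j}L$ is the projector on the $j$-th coordinate, and Duhamel's formula gives
\[
V^{-1}\partial_{p_j}V=i\kappa t\int_0^1U^{-1/2}e^{-is\kappa tL}E_j\,e^{is\kappa tL}U^{1/2}\,ds .
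\]
By first order perturbation theory, $i\kappa\,\partial_{p_j}x_k(t)=f_k^*V^{-1}(\partial_{p_j}V)f_k$. So the first formula holds with
\[
K_t(k,j)=\int_0^1|f_k^s(j)|^2ds,\qquad f_k^s=e^{is\kappa tL}U^{1/2}f_k .
\]
For each $s$ the $f_k^s$ form an orthonormal basis, hence $K_t$ is doubly stochastic.

The $f_k^s$ are eigenvectors of $V_s=e^{is\kappa tL}Ue^{i(1-s)\kappa tL}$, with the same eigenvalues as before. Thus, for $q=m\kappa$,
\begin{equation}\label{Vs}
\sum_kK_t(k,j)\,e^{iqx_k(t)}=\int_0^1(V_s^m)_{jj}\,ds .
\end{equation}
We now reorder the factors of $V_s^m$. With $\mathbf e=(1,\dots,1)^T$, the definition of $L$ gives
\[
U^{1/2}LU^{-1/2}-U^{-1/2}LU^{1/2}=g\kappa\,(I-\mathbf e\mathbf e^*).
\]
Hence $ULU^{-1}-L$ has trace norm at most $2g\kappa N$. By Duhamel's formula again,
\[
\big\|[U^{\pm1},e^{i\tau L}]\big\|_{\rm tr}\le2g\kappa N|\tau|,\qquad\tau\in\R .
\]
Move the $|m|$ factors $U^{\pm1}$ of $V_s^m$ to the left, one after the other. Each passes a single exponential $e^{i\tau L}$, with $|\tau|\le|m\kappa t|$. All factors are unitary, so
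\[
\big\|V_s^m-U^me^{iqtL}\big\|_{\rm tr}\le 2gN|t|q^2 .
\]
The trace norm bounds the sum of the moduli of the diagonal entries, and $(U^me^{iqtL})_{jj}=e^{iqx_j(0)}(e^{iqtL})_{jj}$. Together with \eqref{Vs}, this proves \eqref{transport}.
\end{proof}

We write $K_{s,t}$ for the matrix $K_{t-s}$ computed from the state at time $s$. Under $\PP_N$ it has the same law as $K_{t-s}$.

\begin{lemma}\label{lem:IBP}
Take finitely many times $t_i\ge0$ and real numbers $c_{ij}$, $j\in\Z/N\Z$, and let $Z=\sum_{i,j}c_{ij}\,(x_j(t_i)-x_j(0))$. If $f\in C^1(\R)$ and $f'$ grows at most polynomially, then under $\PP_N$
\[
\E[Zf(Z)]=\E[\Gamma f'(Z)],
\]
where
\[
\Gamma=\frac1\beta\sum_{i,i'}\int_0^{t_i}\sum_{j,k}c_{ij}c_{i'k}\Big[(t_{i'}-s)K_{s,t_{i'}}(k,j)+sK_{s,0}(k,j)\Big]ds .
\]
\end{lemma}

\begin{proof}
We have $Z=\sum_{i,j}c_{ij}\int_0^{t_i}p_j(s)\,ds$. For fixed $s$, the $p_j(s)$ are independent centred Gaussians of variance $1/\beta$, independent of $r(s)$. In particular $Z$ has all moments. Regard $Z$ as a function of $(r(s),p(s))$. By Proposition~\ref{prop:K},
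\[
\frac{\partial Z}{\partial p_j(s)}=\sum_{i',k}c_{i'k}\Big[(t_{i'}-s)K_{s,t_{i'}}(k,j)+sK_{s,0}(k,j)\Big],
\]
which is bounded. Gaussian integration by parts gives
\[
\E[p_j(s)f(Z)]=\frac1\beta\,\E\Big[f'(Z)\frac{\partial Z}{\partial p_j(s)}\Big].
\]
Multiply by $c_{ij}$, integrate over $s\in[0,t_i]$, and sum.
\end{proof}

\section{Link with free transport and the Gaussian limit}

Here we prove Theorems~\ref{thm:BM} and~\ref{thm:field} and Corollary~\ref{cor:inf}. By Lemma~\ref{lem:IBP}, $Z$ is nearly Gaussian when $\Gamma$ is nearly constant. The main step is therefore the following law of large numbers.

\begin{prop}\label{prop:LLN}
Let $\varphi,\psi\in C_c^\infty(\R)$ be real and let $\tau\in\R$. As $T,N\to\infty$ with $T/N\to0$,
\[
\frac1T\sum_{j,k}\varphi\Big(\frac jT\Big)\psi\Big(\frac kT\Big)K_{\tau T}(k,j)\longrightarrow A_{\varphi,\psi}(\tau):=\iint\varphi(u)\,\psi(u+\tau\la)\,\rho(\la)\,d\la\,du
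\]
in $L^1(\PP_N)$. Here the labels range over $(-N/2,N/2]$.
\end{prop}

The proof needs three lemmas. We write $\|\cdot\|_n$ for the norm of $L^n(\PP_N)$. Constants may depend on $g$, $\beta$ and on fixed data such as $\varphi,\psi,\tau$, but not on $N$ or $T$.

\begin{lemma}[Static estimates]\label{lem:static}
Under $\PP_N$ the following hold.
\begin{enumerate}
\item[(i)] $\|x_k-x_j-(k-j)\|_n\le C_n|k-j|^{1/2}$ for all $j,k\in\Z$ and $n\ge1$.
\item[(ii)] If $F$ is a real $C^1$ function of Hermitian matrices which is $M$-Lipschitz for the Hilbert--Schmidt norm, then $\Var F(L)\le M^2/\beta$.
\item[(iii)] $\E\,r_j^{-6}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Brascamp--Lieb inequality \cite{BL76}. It states that, for a probability density proportional to $e^{-\beta H}$ on an open convex set, with $\Hess H>0$,
\[
\Var F\le\beta^{-1}\,\E\big\langle\nabla F,(\Hess H)^{-1}\nabla F\big\rangle .
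\]
For a variation $\delta=(\delta x,\delta p)$ we have
\[
\Hess H(\delta,\delta)=\sum_j\delta p_j^2+\sum_{j<k}(b^2)''(x_k-x_j)\,(\delta x_k-\delta x_j)^2 .
\]
On $(0,N)$ the function $b$ is positive and convex, so $(b^2)''\ge2(b')^2$. This means that $\Hess H(\delta,\delta)\ge\|\delta L\|_{\HS}^2$, and (ii) follows.

We also have $(b^2)''(x)=\sum_m6g^2(x+mN)^{-4}$. Keeping only neighbours on the circle, we get $\Hess H(\delta,\delta)\ge6g^2\sum_j\delta r_j^2/r_j^4$. For a function $F$ of the gaps, this yields
\begin{equation}\label{BLr}
\Var F\le\frac1{6\beta g^2}\sum_{j=1}^N\E\big[r_j^4\,(\partial_{r_j}F)^2\big].
\end{equation}
Linear images of a log-concave measure are log-concave, and a real log-concave variable $Y$ satisfies $\|Y\|_n\le C_n\|Y\|_1$ \cite{Bo74}. By symmetry $\E r_j=1$, so $\E r_j^4\le C$. For $1\le m<N$, \eqref{BLr} then gives $\Var(r_1+\dots+r_m)\le Cm$, and log-concavity gives the higher moments. Periodicity and shift invariance complete the proof of (i).

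For each $N$, all negative moments of $r_1$ are finite, because $H\geq g^2/r_1^2$. By \eqref{BLr},
\[
\Var(r_1^{-n})\le Cn^2\,\E\,r_1^{2-2n}.
\]
In particular $\Var(1/r_1)\le C$. Since $\PP_N(r_1\ge1/2)\ge c>0$ by the Paley--Zygmund inequality, it follows that $\E r_1^{-2}\le C$. Taking $n=2$ and then $n=3$ gives (iii).
\end{proof}

\begin{lemma}[Displacements]\label{lem:disp}
For $|t-s|\le N$, $j\in\Z$ and $n\geq1$,
\[
\|x_j(t)-x_j(s)\|_n\le C_n|t-s|^{1/2}.
\]
\end{lemma}

\begin{proof}
By stationarity we may take $j=0$ and $s=0<t$. For $t\le1$ the left side is at most $t\|p_0\|_n$. For $1\le t\le N$, let $m=\lceil t\rceil$ and
\[
Z=\frac1m\sum_{j=1}^m\big(x_j(t)-x_j(0)\big).
\]
The response matrices are stochastic, so in Lemma~\ref{lem:IBP} we have $0\le\Gamma\le t^2/(\beta m)\le t/\beta$. Hence $\E Z^{2n}\le(2n-1)(t/\beta)\,\E Z^{2n-2}$, and $\|Z\|_n\le C_n\sqrt t$. Finally,
\[
x_0(t)-x_0(0)-Z=\frac1m\sum_{j=1}^m\Big[\big(x_j(0)-x_0(0)-j\big)-\big(x_j(t)-x_0(t)-j\big)\Big],
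\]
whose norm is at most $C_n\sqrt m$ by Lemma~\ref{lem:static}(i) and stationarity.
\end{proof}

The formula in the next lemma is the one of \cite{BKMC21,Spo23}. We include a proof.

\begin{lemma}[Density of states]\label{lem:DOS}
The mean empirical measure $\nu_N$ of the eigenvalues of $L$ converges weakly to $\rho(\la)\,d\la$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:known}(iii), the ordered eigenvalues have density proportional to $\exp(-\frac\beta2\sum\la_\alpha^2)$ on $\{\la_{\alpha+1}-\la_\alpha>a/N\}$. The numbers $y_\alpha=\la_\alpha-\frac{a}{2N}(2\alpha-N-1)$ are only constrained to increase. If $\mu_N$ is their empirical measure, then
\begin{equation}\label{lay}
\la_\alpha=y_\alpha+\frac a2\int\sgn(y_\alpha-y')\,d\mu_N(y').
\end{equation}
After a uniform random permutation, $y$ has density on $\R^N$ proportional to
\[
\exp\Big(-\frac\beta2\sum_\alpha y_\alpha^2-\frac{\beta a}{2N}\sum_{\alpha<\alpha'}|y_\alpha-y_{\alpha'}|\Big).
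\]
This is a Gaussian times a log-concave function, so $\Var\int f\,d\mu_N\le\|f'\|_\infty^2/(\beta N)$ by \cite{BL76}. Integration by parts along $\sum y_\alpha\partial_{y_\alpha}$ gives $\E\int y^2d\mu_N\le1/\beta$. Hence every subsequence has a further subsequence along which $\mu_N$ converges in probability to a deterministic probability measure $\mu$.

Let $f\in C_c^1(\R)$ and integrate by parts along $\sum f(y_\alpha)\partial_{y_\alpha}$. In the limit we obtain
\[
\int f'd\mu=\beta\int yf(y)\,d\mu(y)+\frac{\beta a}4\iint\big(f(y)-f(y')\big)\sgn(y-y')\,d\mu(y)\,d\mu(y'),
\]
since all the integrands are bounded and continuous. In the sense of distributions, this reads
\[
\mu'=-\beta\,\la(y)\,\mu,\qquad \la(y):=y+\frac a2\int\sgn(y-y')\,d\mu(y').
\]
Thus $\mu'$ is a locally finite measure, and $\mu$ has a density, which we also denote by $\mu$. It follows that $\la(\cdot)$ is continuous, that $\mu$ is positive and $C^1$, and that $\la'=1+a\mu$.

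Define $\tilde w$ on $\R$ by $\tilde w(\la(y))=\mu(y)$. Then $\frac{d}{d\la}(\log\tilde w+a\tilde w)=-\beta\la$, so $\tilde w=W(\tilde ze^{-\beta\la^2/2})$ for some $\tilde z>0$. The image of $\mu$ under $\la(\cdot)$ has density $\tilde w/(1+a\tilde w)$. It has mass one, so $\tilde z=z$ and this density is $\rho$. As $\mu$ has no atoms, the distribution functions of $\mu_N$ converge uniformly in probability. The lemma now follows from \eqref{lay}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LLN}]
Let $t=\tau T$ and $\operatorname{supp}\psi\subset[-M,M]$, and periodize $\psi$:
\[
\Psi(x)=\sum_{m\in\Z}\psi\Big(\frac{x+mN}T\Big)=\sum_{q\in\kappa\Z}\Psi_q\,e^{iqx},\qquad \Psi_q=\frac TN\,\widehat\psi(qT).
\]
For $T/N$ small, $\Psi$ is bounded and $C/T$-Lipschitz, $\Psi(k)=\psi(k/T)$ for $|k|\le N/2$, and
\begin{equation}\label{Fourier}
\sum_q|\Psi_q|\,(1+|qT|)^2\le C .
\end{equation}

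\emph{Step 1: from labels to positions.} Since $x_0(0)=0$, Lemmas~\ref{lem:static} and~\ref{lem:disp} give
\[
\|x_k(t)-k\|_4\le C(|k|+T)^{1/2}.
\]
For $|k|\le2MT$, this implies $\E|\Psi(x_k(t))-\Psi(k)|\le CT^{-1/2}$. For $2MT<|k|\le N/2$, the point $k$ is at distance at least $|k|/2$ from the support of $\Psi$, so the same expectation is at most $C/k^2$ by Markov's inequality. The sum over $k$ is therefore $O(\sqrt T)$. Because $\sum_jK_t(k,j)=1$, we may replace $\psi(k/T)$ by $\Psi(x_k(t))$ in the statement, with an error $O(T^{-1/2})$ in $L^1$.

\emph{Step 2: free transport.} By shift invariance, the $N$ terms on the left of \eqref{transport} have the same expectation, which is thus at most $2g|t|q^2$. With \eqref{Fourier}, we get for every $j$
\[
\E\Big|\sum_kK_t(k,j)\Psi(x_k(t))-\sum_q\Psi_q\,e^{iqx_j(0)}\big(e^{iqtL}\big)_{jj}\Big|\le\frac CT .
\]
For $|j|\le CT$, replacing $e^{iqx_j(0)}$ by $e^{iqj}$ costs $O(T^{-1/2})$, by Lemma~\ref{lem:static}(i) and \eqref{Fourier}. So the quantity in the statement differs by $O(T^{-1/2})$ in $L^1$ from
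\[
S(L)=\frac1T\sum_q\Psi_q\Tr\big(M_q\,e^{iqtL}\big),\qquad M_q=\diag\big(\varphi(j/T)e^{iqj}\big).
\]

\emph{Step 3: concentration.} We have $\|M_q\|_{\HS}\le C\sqrt T$, and $L\mapsto e^{iqtL}$ is $|qt|$-Lipschitz for the Hilbert--Schmidt norm. By \eqref{Fourier}, the real function $S$ is $CT^{-1/2}$-Lipschitz. Lemma~\ref{lem:static}(ii) gives $\Var S(L)\le C/T$.

By shift invariance $\E(e^{iqtL})_{jj}=\int e^{iqt\la}d\nu_N(\la)$, so
\[
\E S(L)=\int\frac1T\sum_j\varphi\Big(\frac jT\Big)\Psi(j+t\la)\,d\nu_N(\la).
\]
The integrand is uniformly bounded, and it converges to $\int\varphi(u)\psi(u+\tau\la)\,du$ locally uniformly in $\la$. By Lemma~\ref{lem:DOS}, $\E S(L)\to A_{\varphi,\psi}(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:BM} and~\ref{thm:field}]
By Lemmas~\ref{lem:static}(i) and~\ref{lem:disp},
\begin{equation}\label{Kolm}
\|D_T(u,t)-D_T(u',t')\|_n\le C_n\big(|u-u'|^{1/2}+|t-t'|^{1/2}\big)
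\end{equation}
whenever $|t-t'|\le N/T$. Since $D_T(u,0)=0$, Kolmogorov's criterion shows that $(D_T)$ is tight.

To identify the limit, take finitely many real $\varphi_i\in C_c^\infty(\R)$ and $t_i\ge0$, and set
\[
Z_T=\sum_i\frac1T\sum_j\varphi_i\Big(\frac jT\Big)D_T\Big(\frac jT,t_i\Big).
\]
Apply Lemma~\ref{lem:IBP} with the times $Tt_i$ and with $c_{ij}=T^{-3/2}\varphi_i(j/T)$, and rescale $s$ by $T$. The sums in Proposition~\ref{prop:LLN} are bounded by a deterministic constant, uniformly in $\tau$. By that proposition, stationarity and dominated convergence, $\Gamma$ converges in $L^1$ to the constant
\[
\gamma=\frac1\beta\sum_{i,i'}\int_0^{t_i}\Big[(t_{i'}-s)A_{\varphi_i,\varphi_{i'}}(t_{i'}-s)+sA_{\varphi_i,\varphi_{i'}}(-s)\Big]ds .
\]
The characteristic function $\phi_T(\theta)=\E e^{i\theta Z_T}$ therefore satisfies
\[
\phi_T'(\theta)=-\theta\,\E\big[\Gamma e^{i\theta Z_T}\big]=-\gamma\theta\,\phi_T(\theta)+o(1)
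\]
locally uniformly in $\theta$. Hence $\phi_T(\theta)\to e^{-\gamma\theta^2/2}$.

It remains to compute $\gamma$. An integration by parts in $\la$ and \eqref{rho'} give
\begin{align*}
\frac{d}{d\tau}\big(\tau A_{\varphi,\psi}(\tau)\big)&=\iint\varphi(u)\,\partial_\la\big(\la\psi(u+\tau\la)\big)\rho(\la)\,d\la\,du\\
&=\beta\iint\varphi(u)\,\psi(u+\tau\la)\,\la^2\chi(\la)\,d\la\,du .
\end{align*}
The bracket in the definition of $\gamma$ is the integral of this derivative over $[-s,t_{i'}-s]$. Substituting $\tau=s'-s$ and $u=y+\la s$, we find
\[
\gamma=\iint\Big(\sum_i\la\int_0^{t_i}\varphi_i(y+\la s)\,ds\Big)^2\chi(\la)\,d\la\,dy .
\]
Now $\la\int_0^{t}\varphi(y+\la s)\,ds=\int\varphi(u)(\one_{y<u}-\one_{y+\la t<u})\,du$. By \eqref{LC}, $\gamma$ is thus the variance of $\sum_i\int\varphi_i(u)D(u,t_i)\,du$.

By \eqref{Kolm}, $Z_T-\sum_i\int\varphi_i(u)D_T(u,t_i)\,du\to0$ in $L^1$. These linear functionals determine the law of a continuous field, so Theorem~\ref{thm:field} is proved.

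Finally, $D(0,\cdot)$ is a centred Gaussian process with covariance $\min(s,t)\int|\la|\chi$, and $\int|\la|\chi=2\rho(0)/\beta$ by \eqref{rho'}. This gives Theorem~\ref{thm:BM}. The moments converge by \eqref{Kolm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inf}]
Jensen's inequality gives $(x_{j+m}-x_j)^{-3}\le m^{-4}\sum_{i=1}^mr_{j+i}^{-3}$. By Lemma~\ref{lem:static}(iii), at every time,
\begin{equation}\label{force}
\big\|(x_{j+m}-x_j)^{-3}\big\|_2\le Cm^{-3}.
\end{equation}
Hence $\|\ddot x_j(t)\|_2\le C$. Since $x_j(0)$ and $p_j(0)$ are tight, the paths are tight in $C^1(\R)^\Z$. Next,
\[
\E\sup_{|t|\le t_0}\frac1{r_j(t)}\le\E\frac1{r_j}+2t_0\,\E\frac{|p_j-p_{j-1}|}{r_j^2}\le C(1+t_0),
\]
so there are no collisions under $\PP$. In the integrated form of \eqref{CM}, the terms with $|k-j|\le m$ are continuous functionals at collision-free paths. By \eqref{force}, the others sum to $O(m^{-2})$ in $L^2$, uniformly in $N$. So the equation passes to the limit. The same is true of stationarity and of \eqref{Kolm}.

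For each $T$, choose $N\ge T^2$ in the subsequence defining $\PP$ such that the laws of $D_T$ under $\PP_N$ and $\PP$ are at Prokhorov distance at most $1/T$. Theorem~\ref{thm:field} then gives the convergence under $\PP$, and \eqref{Kolm} gives that of the moments.
\end{proof}

\section{Large deviations of the current}\label{sec:LD}

We now prove Theorem~\ref{thm:LD}. Let $\Neg(A)$ be the number of negative eigenvalues of a Hermitian matrix $A$. By Theorem~\ref{thm:known}(i),
\begin{equation}\label{J}
J_v(t)=\Neg(X)-\Neg\big(X/t+L-v\big).
\end{equation}
The problem is thus a static one, which we solve by cutting the line into blocks on which $X/t$ is almost constant. We shall use the inequality
\begin{equation}\label{pert}
\Neg(A+\eta)-\eta^{-2}\|E\|_{\HS}^2\le\Neg(A+E)\le\Neg(A-\eta)+\eta^{-2}\|E\|_{\HS}^2,\qquad\eta>0 .
\end{equation}
It holds because a Hermitian matrix $E$ is the sum of one of norm at most $\eta$ and one of rank at most $\eta^{-2}\|E\|^2_{\HS}$.

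For a bounded set $B$ and a function $\Phi$ of the configuration, put
\[
\cZ_B[\Phi]=\sum_{n\ge0}\frac{z^n}{n!}\int_{(B\times\R)^n}e^{-\beta H+\Phi}\,dx\,dp .
\]

\begin{lemma}[Emptying a set]\label{lem:empty}
Suppose that $\Phi$ changes by at most $c$ when one particle is removed. Let $S\subset B$ and $C=ze^c\sqrt{2\pi/\beta}$. Then the configurations with exactly $k$ particles in $S$ contribute at most $\frac{(C|S|)^k}{k!}\cZ_{B\setminus S}[\Phi]$ to $\cZ_B[\Phi]$. In particular,
\[
\cZ_{B\setminus S}[\Phi]\le\cZ_B[\Phi]\le e^{C|S|}\cZ_{B\setminus S}[\Phi].
\]
The same holds on the circle, and for any nonnegative pair potential.
\end{lemma}

\begin{proof}
Drop all the interactions that involve a particle in $S$, remove these particles from $\Phi$ at the cost of a factor $e^{ck}$, and integrate them out.
\end{proof}

Removing a particle deletes a row and a column from $X$ and $L$. By interlacing, the lemma applies to multiples of $J_v(t)$ and of $\Neg(L-u)$. It also shows that, if $|S|=O(\ell)$ and $\ell\to\infty$, the configurations with more than $\ell^{5/4}$ particles in $S$ contribute a fraction $o(1)$ of the partition function.

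\begin{lemma}[One block]\label{lem:block}
Let $\theta_1,\theta_2,u\in\R$ and $\Phi=\theta_1n+\theta_2\Neg(L-u)$, where $n$ is the number of particles. Then, on the line,
\[
\lim_{\ell\to\infty}\frac1\ell\log\cZ_{[0,\ell]}[\Phi]=G(\theta_1,\theta_2,u):=\int_\R W(\zeta(\la))\,d\la,
\]
where $\zeta(\la)=z\exp(-\beta\la^2/2+\theta_1+\theta_2\one_{\la<u})$.
\end{lemma}

\begin{proof}
Consider first the circle of length $\ell$. By Theorem~\ref{thm:known}(iii), with $y=\ell\la$, its partition function is
\[
\sum_{n\ge0}\int_{y_{\alpha+1}-y_\alpha>a}\ \prod_{\alpha=1}^n\zeta(y_\alpha/\ell)\,dy .
\]
This describes hard rods of length $a$ with a slowly varying activity. For a constant activity $\zeta$ on an interval of length $s$, the hard rod partition function is
\[
\sum_{n\ge0}\frac{\zeta^n}{n!}\big(s-(n-1)a\big)_+^n=e^{sW(\zeta)+o(s)},
\]
which is Tonks' formula \cite{To36}.

Split $[-M,M]$ into finitely many intervals in the variable $\la$. For an upper bound, drop the exclusion between different intervals, replace $\zeta$ by its supremum on each, and bound the contribution of $|\la|>M$ by $\exp(\ell\int_{|\la|>M}\zeta)$. For a lower bound, leave $|\la|>M$ empty, shorten each interval by $a/\ell$, and use the infimum of $\zeta$. Refining the partition and letting $M\to\infty$ proves the formula for the circle.

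To pass to the line, fix $\delta\in(0,1)$. By Lemma~\ref{lem:empty}, confining the particles on the circle to $[0,(1-\delta)\ell]$ changes the logarithm of the partition function by $O(\delta\ell)$. For $0<|x|\le(1-\delta)\ell$, the function $b$ of the circle satisfies
\[
|b(x)-g/x|\le C_\delta/\ell,\qquad |b(x)^2-g^2/x^2|\le C_\delta/\ell^2 .
\]
In both models we may assume that $n\le\ell^{5/4}$. Then the two energies differ by $O_\delta(\sqrt\ell)$, and the difference $E$ of the two Lax matrices has $\|E\|^2_{\HS}=O_\delta(\sqrt\ell)$. Fix $\eta>0$. By \eqref{pert}, up to an error $O(\delta)+o(1)$, the number $\ell^{-1}\log\cZ_{[0,(1-\delta)\ell]}[\Phi]$ for the line lies between the two values $G(\theta_1,\theta_2,u\pm\eta)$. Since $G$ is continuous in $u$, we conclude by letting $\eta,\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LD}]
Fix $\theta$ and $v$. Let $M$ and $1/\eps$ be large integers. We let $t\to\infty$ first, then $\eps\to0$, then $M\to\infty$. Define the blocks and the outer region by
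\[
B_i=t\,[\,i\eps+\eps^2,\,(i+1)\eps-\eps^2\,]\quad(-M/\eps\le i<M/\eps),\qquad \Omega=\{Mt<|x|\le R\}.
\]
We write $X_i,L_i$ and $X_\Omega,L_\Omega$ for the matrices of the particles in $B_i$ and in $\Omega$, and $n_i$ for the number of particles in $B_i$.

\emph{Step 1: decoupling.} The rest of $[-R,R]$ has length $4M\eps t$. By Lemma~\ref{lem:empty}, emptying it changes $\log\cZ_{[-R,R]}[\theta J_v(t)]$ by $O(M\eps t)$. We may also assume that $\sum n_i\le t^{5/4}$. Set
\[
\Theta=\sum_{x_k\in\Omega}\frac{t^2}{x_k^2}\Big(1+p_k^2+\sum_{x_l\in\Omega,\ l\ne k}\frac{g^2}{(x_k-x_l)^2}\Big),\qquad E=L-\Big(L_\Omega\oplus\bigoplus_iL_i\Big).
\]
The interaction energy between different pieces is $\frac12\|E\|_{\HS}^2$. Different blocks are at distance at least $2\eps^2t$, and a point $x\in\Omega$ is at distance at least $\eps^2|x|/M$ from every block. Hence
\begin{equation}\label{Ebound}
\|E\|_{\HS}^2\le C_{M,\eps}\big(t^{1/2}+t^{-3/4}\Theta\big).
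\end{equation}

Apply \eqref{pert} to \eqref{J} with $\eta=\eps$. Up to an error $\eps^{-2}\|E\|^2_{\HS}$, this bounds $J_v(t)$ above and below by the sum of the currents of the separate pieces, with $v$ replaced by $v'=v\pm\eps$.

For the outer region, Sylvester's law of inertia gives
\[
\Neg(X_\Omega/t+L_\Omega-v')=\Neg(\sgn X_\Omega+Y),\qquad Y=t\,|X_\Omega|^{-1/2}(L_\Omega-v')|X_\Omega|^{-1/2}.
\]
Since $2|x_kx_l|^{-1}\le x_k^{-2}+x_l^{-2}$, we have $\|Y\|_{\HS}^2\le C\Theta$, with $C$ depending only on $v$. By \eqref{pert} with $\eta=1/2$, the current of the outer region is at most $4C\Theta$ in modulus.

On $B_i$ we have $\|X_i/t-i\eps\|\le\eps$ and $\Neg(X_i)=\one_{i<0}\,n_i$. Together with \eqref{Ebound}, this shows that for large $t$
\[
\sum_i\Phi_i^--C_0\Theta-o(t)\ \le\ \theta J_v(t)-\frac\beta2\|E\|^2_{\HS}\ \le\ \sum_i\Phi_i^++C_0\Theta+o(t).
\]
Here the terms $o(t)$ are deterministic, $C_0$ depends only on $\theta$ and $v$, and
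\[
\Phi_i^\pm=\theta\,\one_{i<0}\,n_i-\theta\Neg(L_i-u_i^\pm)
\]
for deterministic $u_i^\pm$ with $|u_i^\pm-(v-i\eps)|=2\eps$.

We integrate these bounds. Lemma~\ref{lem:empty}, applied to the decoupled system, allows us to drop the constraint on $\sum n_i$ again, and the integrals then factorize. Dividing by the corresponding estimate for $\theta=0$, we obtain
\begin{equation}\label{upper}
\log\E_{\QQ_R}e^{\theta J_v(t)}\le\sum_i\log\frac{\cZ_{B_i}[\Phi_i^+]}{\cZ_{B_i}[0]}+\log\frac{\cZ_\Omega[C_0\Theta]}{\cZ_\Omega[-C_0\Theta]}+CM\eps t+o(t).
\end{equation}
The reverse inequality holds with $\Phi_i^-$ and with the opposite sign in front of the last three terms.

\emph{Step 2: the outer region.} The derivative of $\log\cZ_\Omega[s\Theta]$ in $s$ is the mean of $\Theta$ under the grand canonical measure with weight $e^{-\beta H+s\Theta}$. Let $|s|\le C_0$ and $M^2\ge4C_0/\beta$, so that $|s|t^2/x^2\le\beta/4$ on $\Omega$. This weight is then a product of one-body factors bounded by $Ce^{-\beta p^2/4}$ and of pair factors bounded by $\exp(-\beta g^2/(2(x-x')^2))\le1$.

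A correlation function of such a measure is at most the product of the factors internal to its own points, because the other factors involving these points are at most one. Since $\int_\R r^{-2}e^{-\beta g^2/(2r^2)}dr<\infty$, the mean of $\Theta$ is at most
\[
C\int_{|x|>Mt}\frac{t^2}{x^2}\,dx=\frac{2Ct}M ,
\]
uniformly in $R$. Integrating over $s\in[-C_0,C_0]$, we see that the second term in \eqref{upper} is $O(t/M)$.

\emph{Step 3: the blocks.} Divide \eqref{upper} and its reverse by $t$. By Lemma~\ref{lem:block}, the sums over $i$ converge to
\[
\sum_i(\eps-2\eps^2)\big[G(\theta\one_{i<0},-\theta,u_i^\pm)-G(0,0,0)\big].
\]
As $\eps\to0$, both of these tend to
\[
\int_{-M}^M\int_\R\Big[W\big(ze^{-\beta\la^2/2+\theta(\one_{y<0}-\one_{y<v-\la})}\big)-W\big(ze^{-\beta\la^2/2}\big)\Big]d\la\,dy .
\]
For fixed $\la$, the function $\one_{y<0}-\one_{y<v-\la}$ equals $\sgn(\la-v)$ on an interval of length $|\la-v|$ and vanishes elsewhere. Since $W(\zeta)\le\zeta$, dominated convergence as $M\to\infty$ gives \eqref{Lambda}.

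\emph{Step 4: the large deviation principle.} The function $\Lambda_v$ is finite and differentiable on $\R$, so the G\"artner--Ellis theorem gives the principle for $J_v(t)/t$. We have
\[
\Lambda_v'(\theta)=\int_\R(\la-v)\,\rho_\theta(\la)\,d\la,
\]
where $\rho_\theta$ is defined by \eqref{rho} with $ze^{\theta\sgn(\la-v)}$ in place of $z$. Thus $\Lambda_v'(0)=-v$, and $\Lambda_v'(\theta)\to\pm\infty$ as $\theta\to\pm\infty$ by monotone convergence. So $\Lambda_v^*$ is finite, convex and continuous, with its minimum at $-v$.

The particles keep their order, so $x_*(t)\ge vt$ if and only if $J_v(t)\ge0$. For $v>0$ this event has exponential rate $\Lambda_v^*(0)=-\min\Lambda_v$. For $v<0$ its complement has that rate.
\end{proof}

\end{document}
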